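\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rema}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\hg}{\widehat g}
\newcommand{\wt}{\widetilde}
\newcommand{\cM}{\mathcal M}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dive}{\operatorname{div}}

\title[Static fluid bodies]{Spherical symmetry of static fluid bodies without an equation of state}
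\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a static, asymptotically flat perfect fluid space-time of mass $M$ is spherically symmetric whenever $M^2\sup(\varrho+3p)$ lies below a universal constant. No equation of state is assumed, the density may be discontinuous and need not increase with the pressure, and the number, shape and separation of the bodies are arbitrary. The result therefore applies to the Einstein-Euler-Entropy system with any distribution of entropy, and it excludes static configurations of several fluid bodies in this range. The proof combines the positive mass theorem with a monotonicity formula built from the torsion functions of the sublevel sets of the lapse.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

The simplest isolated system in General Relativity is a mass of perfect fluid at rest, surrounded by vacuum. One expects that it has to be a single round ball. In Newtonian gravity this goes back to Carleman and Lichtenstein \cite{Ca,Li}, and it holds whatever the equation of state \cite{L77}. The relativistic statement is known as the fluid ball conjecture; see the introduction of \cite{Di} for its place in the theory of fluid bodies. The Newtonian proofs use reflections or rearrangements, and neither is available when the geometry of space is itself an unknown.

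K\"unzle and Savage \cite{KS} showed that spherical models are isolated among static ones. Lindblom \cite{L80} proved that spatial conformal flatness implies spherical symmetry. Masood-ul-Alam \cite{M88}, following his work with Bunting on black holes \cite{BM}, obtained conformal flatness from the positive mass theorem under an assumption on the equation of state. This method was applied to uniform density by Lindblom \cite{L88}, and to equations of state obeying certain differential inequalities by Beig and Simon \cite{BSi} and by Lindblom and Masood-ul-Alam \cite{LM}. Finally, Masood-ul-Alam \cite{M07} treated barotropic fluids whose density is a non-decreasing function of the pressure.

These results allow strong gravitational fields, but they rest on a conformal factor which is a function of the lapse $V$ and is constructed from one equation of state $\varrho=\varrho(p)$. Two natural situations lie outside this framework.

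(i) For the Einstein-Euler-Entropy system \cite{Di}, the density depends on the entropy as well as on the pressure, and the static equations leave the entropy undetermined. There is then no prescribed relation between $\varrho$ and $p$, and no monotonicity.

(ii) If several bodies are present, each has its own composition and its own value of $V$ at the surface, so that $\varrho$ and $p$ are not functions of $V$. Beig and Schoen \cite{BSc} excluded static configurations of bodies separated by a non-compact totally geodesic surface. Without such a hypothesis the fluid nature of the matter has to be used, since static systems of two weakly gravitating elastic bodies do exist \cite{AS}.

We are thus led to the following problem:

\emph{Show that a static, asymptotically flat perfect fluid space-time with $\varrho\geq0$ and $p\geq0$ is spherically symmetric, with no assumption on the equation of state or on the number of bodies.}

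We solve it when the scale invariant number $M^2\sup(\varrho+3p)$ is smaller than a universal constant; see theorem \ref{main}. Thus a counterexample would have to contain matter for which $\varrho+3p$ exceeds a fixed fraction of the mean density of a black hole of the same total mass. We do not settle the problem for arbitrarily strong fields. On the other hand, the theorem is not a perturbation of a given Newtonian star: one constant serves for all density profiles and all configurations, and these form no compact family.

As in the works above, we deform the spatial metric conformally to a scalar-flat one and show that the latter has zero mass. What is new is the upper bound for this mass. In the Newtonian limit it reads as follows. Let $U$ be the potential, let $v_t$ solve $\Delta v_t=3$ in $\{U<t\}$ with zero boundary values, and put $\Pi=(|\nabla v_t|^2-2v_t)/|\partial_tv_t|$. Then $\Pi$ is subharmonic, and
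\[
\int|\nabla U|^2-24\pi\int p=\int dt\int_{\{U<t\}}\Delta\Pi\ \geq0 .
\]
The virial theorem says that the left-hand side vanishes. We find an exact relativistic version of this identity, and the positive mass theorem takes the place of the virial theorem. The numerator of $\Pi$ is Weinberger's function \cite{We}, which is closely related to Reilly's proof of Alexandrov's theorem \cite{Re}. Torsion functions of the regions bounded by level sets were used to prove symmetry for planar incompressible flows by G\'omez-Serrano, Park, Shi and Yao \cite{GPSY}.

\subsection{Outline of the paper and notation.}
In section \ref{setting} we state the hypotheses and the main theorem. In section \ref{formalism} we fix the conformal gauge and derive the main identity. The theorem is proved in section \ref{proof}, and section \ref{further} contains some closing remarks. The a priori estimates that follow from the smallness hypothesis are proved in the appendix.

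\begin{notation}
We denote by $\ve_0$ the constant of theorem \ref{main}, and by $\eta$ positive numbers that depend only on $\ve_0$ and tend to zero with it. The letter $C$ denotes universal constants, whereas $c>0$ and $C'$ may depend on the functions under consideration. We fix $\alpha\in(0,1)$. All $O(\cdot)$ terms at infinity may be differentiated, each derivative gaining one power of decay.
\end{notation}

\section{The basic setting and the main result.}\label{setting}

Consider a space-time $\RR\times\Si$ with metric $V^2(dx^0)^2-g$, where the function $V>0$ and the Riemannian metric $g$ do not depend on $x^0$, and a perfect fluid with density $\varrho$, pressure $p$ and four-velocity $V^{-1}\partial_0$. In geometric units the Einstein-Euler equations become
\begin{equation}\label{static}
\begin{gathered}
\Ric_g=V^{-1}\nabla^2V+4\pi(\varrho-p)g,\qquad \Delta_gV=4\pi(\varrho+3p)V,\\
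dp=-(\varrho+p)V^{-1}dV .
\end{gathered}
\end{equation}
The conservation laws for rest mass and entropy hold automatically, so (\ref{static}) is also the static Einstein-Euler-Entropy system.

\begin{defi}\label{config}
A \emph{static fluid configuration} is a solution $(\Si,g,V,\varrho,p)$ of (\ref{static}) with the following properties.

(a) $(\Si,g)$ is a complete connected three-manifold without boundary, and $g$ and $V>0$ are of class $C^{1,1}$.

(b) $\varrho$ and $p$ are non-negative, bounded and compactly supported, and $p$ is Lipschitz. All fields are smooth outside finitely many level sets of $V$.

(c) The complement of a compact set is diffeomorphic to the exterior of a ball in $\RR^3$, with coordinates $y$ in which
\begin{equation}\label{af}
V=1-\frac M{|y|}+O(|y|^{-2}),\qquad g_{ab}=\Big(1+\frac{2M}{|y|}\Big)\delta_{ab}+O(|y|^{-2}).
\end{equation}
\end{defi}

Condition (b) allows the density to jump at the surfaces of the bodies and at interfaces within them. The expansion (\ref{af}) is the standard form of an asymptotically flat static vacuum end \cite{Be,BM}.

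\begin{theorem}\label{main}
There is a universal constant $\ve_0>0$ such that every static fluid configuration with
\begin{equation}\label{small}
M^2\sup_\Si(\varrho+3p)\leq\ve_0
\end{equation}
is spherically symmetric. More precisely, $\Si$ is diffeomorphic to $\RR^3$, and either the space-time is Minkowski space, or $SO(3)$ acts by isometries of $g$ that preserve $\varrho$ and $p$ and whose orbits are the level sets of $V$.
\end{theorem}

\begin{coro}\label{nbody}
Under assumption (\ref{small}), the support of the matter is empty or a ball. In particular, two or more fluid bodies cannot be in static equilibrium.
\end{coro}

\begin{rema}
The left-hand side of (\ref{small}) is of order $10^{-16}$ for the Sun and $10^{-2}$ for a heavy neutron star. The proof is effective, but we have not computed $\ve_0$.
\end{rema}

\section{The static equations in the level set formalism.}\label{formalism}

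\subsection{Gauge fixing.}
Put
\[
U=\log V,\qquad\hg=V^2g,\qquad f=4\pi(\varrho+3p)V^{-2},\qquad Q=8\pi pV^{-2}.
\]
Then (\ref{static}) becomes
\begin{equation}\label{hat}
\Ric_{\hg}=2\,dU\otimes dU-2Q\,\hg,\qquad\Delta_{\hg}U=f,\qquad dQ=-2f\,dU .
\end{equation}
Moreover $0\leq Q\leq f$, $\int f\,d\mathrm{vol}_{\hg}=4\pi M$, and $\hg=\delta+O(|y|^{-2})$. If $f=0$, then $V=1$ and $g$ is flat, hence Euclidean. We assume from now on that this is not the case. Then $M>0$, and $U<0$ by the maximum principle.

We use $\hg$-harmonic charts. By (\ref{hat}) and elliptic regularity, in these charts $U\in W^{2,q}_{loc}$ for all $q<\infty$ and $\hg\in C^{2,\alpha}$.

The scalar curvature of $g$ is $16\pi\varrho\geq0$. Let $0<\Psi\leq1$ be the solution of $\Delta_g\Psi=2\pi\varrho\Psi$ that tends to $1$ at infinity, and set
\[
\ga=\Psi^4g,\qquad u_1=\Psi^{-1},\qquad u_2=V\Psi^{-1}.
\]
The metric $\ga$ is scalar-flat.

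\begin{convention}
Unless otherwise indicated, all derivatives, norms, curvatures and integrals refer to $\ga$.
\end{convention}

By the covariance of the conformal Laplacian,
\begin{equation}\label{sources}
j_1:=-\Delta u_1=2\pi\varrho u_1^5\geq0,\qquad j_2:=\Delta u_2=2\pi(\varrho+6p)Vu_1^5\geq0 .
\end{equation}
We have
\begin{equation}\label{Uchi}
U=\log(u_2/u_1),\qquad\text{and we put}\quad\chi=\sqrt{u_1u_2},
\end{equation}
so that $\hg=\chi^4\ga$. Since $1/\chi$ solves the conformal Laplace equation of $\hg$, the metric $\ga$ is $C^{2,\alpha}$. For any two positive functions $u_1,u_2$, definitions (\ref{Uchi}) imply
\begin{equation}\label{FK}
\begin{aligned}
\dive(\chi^2\nabla U)&=F,&F&:=u_1j_2+u_2j_1,\\
4\chi\Delta\chi&=K-\chi^2|\nabla U|^2,\qquad&K&:=2(u_1j_2-u_2j_1).
\end{aligned}
\end{equation}
For our solution, (\ref{sources}) gives
\begin{equation}\label{FKtrue}
F=f\chi^6,\qquad K=3Q\chi^6 .
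\end{equation}
At infinity $\chi=1-\mu/(2|y|)+O(|y|^{-3/2})$, where
\begin{equation}\label{mu}
\mu=\frac1{4\pi}\int_\Si(j_2-j_1).
\end{equation}
Since $\ga=\chi^{-4}\hg$, the number $\mu$ is the ADM mass of $\ga$. Our goal is to show that $\mu=0$.

Assumption (\ref{small}) is used only through the next proposition, which is proved in the appendix.

\begin{prop}\label{weak}
If (\ref{small}) holds with $\ve_0$ small enough, then $\Si$ is diffeomorphic to $\RR^3$, $\ga$ is uniformly equivalent to the Euclidean metric, and:

(i) $|U|+|\chi-1|\leq\eta$;

(ii) there is a $C^2$ function $w$ with $1\leq w\leq2$ and $\Delta w=-2|\Ric|\,w$;

(iii) $\mu\geq0$, and there is a global orthonormal frame whose connection form $\omega$ is $C^1$ and satisfies $\int_\Si|\omega|^2\leq C\mu$.
\end{prop}

\subsection{The torsion function.}
Let $\Om\subset\Si$ be a bounded open set, not necessarily connected, with $C^{3,\alpha}$ boundary $S$, outer normal $\nu$ and mean curvature $H=\dive_S\nu$. For a function $q$ on $S$, we denote by $\wt q$ its harmonic extension to $\Om$, and we put $\La q=\partial_\nu\wt q$. The operator $\La$ is symmetric in $L^2(S)$. If $q$ is defined on all of $\Si$, these symbols refer to its restriction to $S$.

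Let $v<0$ solve $\Delta v=3$ in $\Om$, $v=0$ on $S$, and define
\[
\vp=\partial_\nu v>0,\qquad B=\nabla^2v-\ga,\qquad P=|\nabla v|^2-2v .
\]
The tensor $B$ is trace-free, so $|B(X)|^2\leq\frac23|B|^2|X|^2$ for every vector $X$. Direct computation and Bochner's formula give
\begin{gather}
\nabla P=2B(\nabla v),\qquad\Delta P=2|B|^2+2\Ric(\nabla v,\nabla v),\label{P}\\
P=\vp^2,\qquad\partial_\nu P=2\vp(2-H\vp)\quad\text{on }S.\label{Pbdry}
\end{gather}

\begin{lemma}\label{sub}
Let $A$ be either $P$ or the squared gradient of a harmonic function, and let $k>0$ be harmonic. Then $A/(kw)$ is subharmonic in $\Om$.
\end{lemma}

\begin{proof}
In both cases Bochner's formula and the above inequality for trace-free tensors give $A\Delta A\geq\frac34|\nabla A|^2-2|\Ric|A^2$. It suffices to work where $A>0$. Let $X,Y,Z$ be the gradients of $\log A$, $\log k$, $\log w$. The curvature terms cancel, and
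\[
\frac{kw}A\,\Delta\Big(\frac A{kw}\Big)\geq-\frac14|X|^2+|Y|^2+|Z|^2+|X-Y-Z|^2 .
\]
The last three terms add up to at least $\frac13|X|^2$.
\end{proof}

The next lemma uses scalar-flatness to show that the Ricci term in (\ref{P}) is of second order after integration.

\begin{lemma}\label{ricci}
For every $k\in C^1(\overline\Om)$ with $k\geq0$,
\[
\Big|\int_\Om k\Ric(\nabla v,\nabla v)\Big|\leq C\int_\Om\Big(k\sqrt P\,|B||\omega|+P|\nabla k||\omega|+kP|\omega|^2\Big).
\]
\end{lemma}

\begin{proof}
Let $e_a$ be the frame of proposition \ref{weak}, $\theta^a$ its dual, and $\omega^a=\pm\frac12\epsilon_{abc}\omega^{bc}$. In dimension three the curvature forms are dual to the Einstein tensor, which here equals $\Ric$. With the appropriate sign, the structure equations therefore give
\[
d\theta^a=O(|\omega|),\qquad d\omega^a=*\Ric(e_a,\cdot)+O(|\omega|^2).
\]
Put $v_a=e_a(v)$. Up to an error $O(\int kP|\omega|^2)$, the integral to be estimated is
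\[
\int_\Om kv_a\,dv\wedge d\omega^a=\int_\Om d(kv_a)\wedge dv\wedge\omega^a .
\]
There is no boundary term, because $dv$ pulls back to zero on $S$. Now $dv_a=\theta^a+B(e_a,\cdot)+O(|\omega||\nabla v|)$ and $|\nabla v|^2\leq P$. Hence all terms are bounded as claimed, except for $-\int k\,dv\wedge\tau$, where $\tau=\theta^a\wedge\omega^a$. As the scalar curvature vanishes, $d\tau=O(|\omega|^2)$. Since $|v|\leq P$ and
\[
-\int_\Om k\,dv\wedge\tau=\int_\Om v\,(dk\wedge\tau+k\,d\tau),
\]
this term obeys the same bound.
\end{proof}

\subsection{Moving domains.}
Let now $\Om_t=\{\vt<t\}$ and $S_t=\{\vt=t\}$, where $\vt$ is continuous, the sets $\Om_t$ are bounded, and $\vt$ is $C^{3,\alpha}$ in the range of levels considered. The preceding objects then depend on $t$. On a regular level we put
\[
\si=|\nabla\vt|,\qquad N=\si^{-1},\qquad h=N\vp,\qquad\ka=\si\vp,
\]
and in $\Om_t$ we put $\Pi=P/\wt h$. By (\ref{Pbdry}),
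\begin{equation}\label{Pi}
\Pi=\ka,\qquad\partial_\nu\Pi=\si\,(4-2H\vp-\si\La h)\quad\text{on }S_t .
\end{equation}
A function given on every regular level is also regarded as a function on $\Si$. A dot denotes the derivative along $N\nu$. Thus $(dA)^{\textstyle\cdot}=HN\,dA$, $\dot\si=N\Delta\vt-H$, and $d\mathrm{vol}=N\,dA\,dt$.

Let $q\in C^{3,\alpha}$ be a fixed function, $D_t=q-\wt q$ and $a=\partial_\nu D_t$. Since $D_t$ vanishes on $S_t$, the function $\partial_tD_t$ is harmonic with boundary values $-Na$. Also $\nabla^2D_t(\nu,\nu)=\Delta q-Ha$ on $S_t$. This yields Hadamard's formula
\begin{equation}\label{had}
\dot a=N\Delta q-HNa-\La(Na).
\end{equation}
When $\Delta q=3$ on a large ball, $D_t$ is the torsion function $v_t$, and we obtain
\begin{equation}\label{hadphi}
\dot\vp=3N-HN\vp-\La h .
\end{equation}
The following lemma will allow us to cross critical levels.

\begin{lemma}\label{cont}
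Let $I$ be a compact interval such that $\vt$ is a Morse function on $\vt^{-1}(I)$ and $|v_t|\leq C'(t-\vt)$ in $\Om_t$ for $t\in I$. Then $D_t$, extended by zero, depends continuously on $t\in I$ in the supremum norm. Moreover, $a$ and $\vp$, defined as zero at the critical points, are continuous on $\vt^{-1}(I)$.
\end{lemma}

\begin{proof}
At critical levels the Dirichlet problems are understood in $H^1_0$. The maximum principle gives $|D_t|\leq C'|v_t|\leq C'(t-\vt)$. Hence $|a|\leq C'\si$, and the maximum principle applied again gives $|D_t-D_{t'}|\leq C'|t-t'|$. Away from the critical points the level sets are uniformly regular, so the $D_t$ are uniformly $C^{1,\alpha}$ up to the boundary. Together with uniform convergence, this gives the continuity of $a$.
\end{proof}

Notice also that the integral of a continuous function over the level sets of a Morse function depends continuously on the level.

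\subsection{The main identity.}
The function $U$ need not be smooth, and its critical points may be degenerate. We therefore first work with approximations of $(u_1,u_2)$, keeping the metric $\ga$ fixed.

\begin{defi}
An \emph{admissible pair} consists of positive functions $u_1,u_2\in C^{3,\alpha}$, tending to $1$ at infinity, such that:

(a) $j_1=-\Delta u_1$ and $j_2=\Delta u_2$ are non-negative and compactly supported;

(b) $U=\log(u_2/u_1)$ is a Morse function with finitely many critical points;

(c) $j_2>0$ on $\{U\leq t_0\}$, for some $t_0<0$ larger than all critical values.
\end{defi}

From here to the end of section \ref{mono_section}, the symbols $U,\chi,F,K$ refer to an admissible pair, through (\ref{Uchi}) and (\ref{FK}). We have $u_1\geq1>u_2$, and we take $\vt=U$, with $t<0$. The function
\begin{equation}\label{barrier}
u_2-e^tu_1
\end{equation}
is subharmonic on $\Si$ and has the sign of $U-t$. It follows that the complement of $\Om_t$ is connected for regular $t$. For $t\leq t_0$ its Laplacian is at least $c$ in $\Om_t$, so that $|v_t|\leq C'(t-U)$, and lemma \ref{cont} applies.

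On regular levels we define
\[
a=\partial_\nu(\chi-\wt\chi),\qquad b=2Na,\qquad m=\chi^2-b^2 .
\]
On $S_t$ we have $u_1=e^{-t/2}\chi$ and $u_2=e^{t/2}\chi$. As $u_1$ is superharmonic and $u_2$ is subharmonic,
\[
0\geq\partial_\nu(u_1-\wt u_1)=e^{-t/2}\big(a-\tfrac12\chi\si\big),\qquad
0\leq\partial_\nu(u_2-\wt u_2)=e^{t/2}\big(a+\tfrac12\chi\si\big).
\]
Therefore
\begin{equation}\label{bchi}
|b|\leq\chi,\qquad m\geq0 .
\end{equation}
We shall also use that, for any $C^{2,\alpha}$ function $q$ on $S_t$, Green's formula gives
\begin{equation}\label{var}
\int_{S_t}\ka\,\big(2q\La q-\La(q^2)\big)=-\int_{S_t}\ka\,\partial_\nu\big(\wt{q^2}-\wt q^{\,2}\big)=2\int_{\Om_t}\wt\ka\,|\nabla\wt q|^2 .
\end{equation}

\begin{prop}\label{identity}
Let
\[
\cM(t)=\int_{S_t}\Big(\vp\,(\chi^2\si^2-4a^2)-4\chi a\Big).
\]
At regular values,
\begin{equation}\label{mainid}
\cM'(t)=\int_{S_t}N\Big(2\ka F-\big(1+\frac{\ka b}\chi\big)K\Big)+J(t),
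\end{equation}
where
\begin{equation}\label{J}
J(t)=\int_{\Om_t}\Big(\wt m\,\Delta\Pi+2\wt\ka\,|\nabla\wt b|^2-2\wt\ka\,|\nabla\wt\chi|^2\Big).
\end{equation}
\end{prop}

\begin{proof}
We have $2a=b\si$ and $2\partial_\nu\chi=b\si+2\La\chi$. The first equation in (\ref{FK}) gives
\[
(\chi^2\si^2)^{\textstyle\cdot}=2F-2H\chi^2\si-\chi\si\,(b\si+2\La\chi).
\]
Using (\ref{had}) with $q=\chi$, (\ref{hadphi}), and the second equation in (\ref{FK}), we find
\begin{align*}
\frac d{dt}\int_{S_t}\vp\chi^2\si^2&=\int_{S_t}\Big(\chi^2\si\,(3-2H\vp-\si\La h)+2\vp F-\ka\chi b\si-2\ka\chi\La\chi\Big),\\
\frac d{dt}\int_{S_t}4\vp a^2&=\int_{S_t}\Big(b^2\si\,(3-2H\vp-\si\La h)+\frac{\vp b}\chi K-\ka\chi b\si-2\ka b\La b\Big),\\
\frac d{dt}\int_{S_t}4\chi a&=\int_{S_t}\big(b^2\si+2b\La\chi-2\chi\La b+NK-\chi^2\si\big)=\int_{S_t}(NK-m\si).
\end{align*}
Subtract the last two lines from the first. In view of (\ref{Pi}), this gives (\ref{mainid}) with
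\[
J=\int_{S_t}\big(m\,\partial_\nu\Pi+2\ka b\La b-2\ka\chi\La\chi\big).
\]
By Green's formula,
\[
\int_{S_t}m\,\partial_\nu\Pi=\int_{\Om_t}\wt m\,\Delta\Pi+\int_{S_t}\ka\,\La(\chi^2-b^2).
\]
Now (\ref{J}) follows from (\ref{var}) with $q=b$ and $q=\chi$.
\end{proof}

The first term in (\ref{mainid}) will be handled by the following inequality.

\begin{lemma}\label{pressure}
If $D$ is a component of $\Om_T$, with $T$ a regular value, then
\[
\int_{\partial D}\vp\chi^6\geq3\int_D\chi^6\Big(1+\frac{\ka b}\chi\Big).
\]
\end{lemma}

\begin{proof}
For regular $t<T$, (\ref{hadphi}) and the symmetry of $\La$ on $\Om_t\cap D$ give
\[
\frac d{dt}\int_{S_t\cap D}\vp\chi^6=\int_{S_t\cap D}\Big(3N\chi^6+3\vp b\chi^5+h\,\big(6\chi^5\La\chi-\La(\chi^6)\big)\Big).
\]
The function $\wt\chi^{\,6}$ is subharmonic, so it lies below the harmonic extension of $\chi^6$. Hence $6\chi^5\La\chi\geq\La(\chi^6)$. Integrate in $t$, using lemma \ref{cont} at the critical values.
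\end{proof}

\section{Proof of theorem \ref{main}.}\label{proof}

\subsection{A pointwise bound.}
We need to know that $\ka$ is small, however complicated the level sets may be. This is a consequence of the following bound for the product of an interior and an exterior gradient, which is in the spirit of \cite{ACF}.

\begin{lemma}\label{acf}
Let $\Om$ be bounded, with $C^{3,\alpha}$ boundary and connected complement. Let $\theta$ be harmonic outside $\Om$, with $\theta=0$ on $\partial\Om$ and $\theta\to1$ at infinity. Then $\vp\,|\nabla\theta|\leq2$ on $\partial\Om$.
\end{lemma}

\begin{proof}
The critical points of $\theta$ form a compact set disjoint from $\partial\Om$. Add to $\theta$ a small multiple of a function that vanishes on $\partial\Om$ and at infinity, and whose Laplacian is non-negative, compactly supported, and positive near this set. Then make a further $C^2$-small perturbation near this set. We obtain a subharmonic $C^{3,\alpha}$ Morse function $\vt$, as close to $\theta$ in $C^1$ as we wish, with the same values on $\partial\Om$ and at infinity. It satisfies $0<\vt<1$ outside $\overline\Om$, $\Delta\vt>0$ at its critical points, and $1-\vt=c|y|^{-1}+O(|y|^{-3/2})$. It suffices to prove the bound for $\vt$. In this proof, $\Om_t$, $\ka$ and the related symbols refer to $\vt$.

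Extend $\vt$ to $\Om$ as $\delta v$, with $\delta>0$ so small that $\delta\vp\leq|\nabla\vt|$ on $\partial\Om$. Then, in the sense of distributions on $\Si$,
\[
\Delta(1-\vt)^{-2}=\frac{6|\nabla\vt|^2}{(1-\vt)^4}+\frac{2\Delta\vt}{(1-\vt)^3}\geq c .
\]
Hence $|v_t|\leq C'\big((1-t)^{-2}-(1-\vt)^{-2}\big)$ for $0\leq t<1$. This shows that lemma \ref{cont} applies on compact subintervals of $[0,1)$, and that $\ka\leq C'\si^2(1-\vt)^{-3}$. Consequently
\[
k(t):=\max_{S_t}\frac\ka w
\]
is continuous and tends to zero as $t\to1$.

On regular levels, (\ref{hadphi}) and (\ref{Pi}) give $\dot\ka=-1+h\Delta\vt+N\partial_\nu\Pi$, and thus
\[
\Big(\frac\ka w\Big)^{\textstyle\cdot}=\frac{-1+h\Delta\vt}w+N\partial_\nu\Big(\frac\Pi w\Big).
\]
By lemma \ref{sub}, $\Pi/w$ is subharmonic, so the last term is non-negative at a point where $k(t)$ is attained. Therefore the lower right derivative of $k$ is at least $-1$, except at finitely many values. We conclude that $k(0)\leq1$, and the lemma follows because $w\leq2$.
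\end{proof}

\begin{coro}\label{kappa}
For an admissible pair, $\ka\leq2(e^{-t}-1)$ on every regular level $S_t$, and $\Pi\leq2\wt\ka$ in $\Om_t$.
\end{coro}

\begin{proof}
Outside $\Om_t$, the subharmonic function (\ref{barrier}) is at most $(1-e^t)\theta$. Both functions vanish on $S_t$, so $e^tu_1\si\leq(1-e^t)|\nabla\theta|$ there. Since $u_1\geq1$, the first claim follows from lemma \ref{acf}. The second holds because $\Pi/w$ is subharmonic and at most $\ka$ on $S_t$.
\end{proof}

\subsection{Monotonicity.}\label{mono_section}
The last term in (\ref{J}) has the wrong sign. We compensate for it by adding to $\cM$ the Dirichlet energy of $\wt\chi$.

\begin{prop}\label{mono}
Let $\ve_0$ be small enough. For an admissible pair with $|U|+|\chi-1|\leq\eta$,
\[
\int_\Si\Big(2\ka F-\big(1+\frac{\ka b}\chi\big)K\Big)\leq-2\int_\Si(j_2-j_1)+C\eta^2\mu .
\]
\end{prop}

\begin{proof}
By corollary \ref{kappa}, $0<\wt\ka\leq C\eta\leq\frac12$. By (\ref{bchi}), $0\leq\wt m\leq4$. Fix a regular value $t$ and put
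\[
X=\wt h^{-1/2}|B|,\qquad Y=\wt h^{-3/2}\sqrt P\,|\nabla\wt h| .
\]
From (\ref{P}),
\[
\Delta\Pi-\frac2{\wt h}\Ric(\nabla v,\nabla v)\geq2X^2-4\sqrt{\tfrac23}\,XY+2Y^2\geq\frac13(X^2+Y^2).
\]
Lemma \ref{ricci} with $k=\wt m/\wt h$ gives
\[
\Big|\int_{\Om_t}\frac{\wt m}{\wt h}\Ric(\nabla v,\nabla v)\Big|\leq C\int_{\Om_t}\Big(\wt m\sqrt\Pi\,(X+Y)|\omega|+\Pi|\nabla\wt m||\omega|+\Pi|\omega|^2\Big).
\]
To control $\nabla\wt m$, observe that $\wt{q^2}-\wt q^{\,2}$ is the variance of $q$ with respect to harmonic measure. Since $|b|\leq\chi\leq2$, the variance of $m$ is at most $C$ times the sum of the variances of $\chi$ and $b$. All three vanish on $S_t$, so we may compare their normal derivatives, and (\ref{var}) yields
\[
\int_{\Om_t}\wt\ka\,|\nabla\wt m|^2\leq C\int_{\Om_t}\wt\ka\,\big(|\nabla\wt b|^2+|\nabla\wt\chi|^2\big).
\]
Insert these estimates in (\ref{J}). Using $\Pi\leq2\wt\ka$ and Young's inequality, we obtain
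\begin{equation}\label{Jlow}
J(t)\geq\int_{\Om_t}\wt\ka\,\big(|\nabla\wt b|^2-3|\nabla\wt\chi|^2-C|\omega|^2\big).
\end{equation}

Next, let $E(t)=\int_{\Om_t}|\nabla\wt\chi|^2$. As $\partial_t\wt\chi=\frac12\wt b$,
\[
E'(t)=\int_{S_t}N|\nabla\wt\chi|^2+\int_{\Om_t}\langle\nabla\wt b,\nabla\wt\chi\rangle .
\]
The function $G=|\nabla\wt\chi|^2/(\wt\ka w)$ is subharmonic by lemma \ref{sub}. Since $\vp/\ka=N$,
\[
\int_{S_t}N|\nabla\wt\chi|^2\geq\int_{S_t}\vp\,G=\int_{\Om_t}(3G-v\Delta G)\geq\frac32\int_{\Om_t}\frac{|\nabla\wt\chi|^2}{\wt\ka}.
\]
It follows that
\[
E'(t)\geq\int_{\Om_t}\Big(\frac{|\nabla\wt\chi|^2}{\wt\ka}-\frac12\wt\ka\,|\nabla\wt b|^2\Big).
\]
Add this to (\ref{Jlow}). Because $1/\wt\ka\geq3\wt\ka$, proposition \ref{weak}(iii) gives
\begin{equation}\label{JE}
J(t)+E'(t)\geq-C\eta\mu .
\end{equation}

It remains to integrate over $\min U<t<0$, an interval of length at most $\eta$. We have $E=\int_{\Om_t}\big(|\nabla\chi|^2+(\chi-\wt\chi)\Delta\chi\big)$. So lemma \ref{cont} shows that $\cM$ and $E$ are continuous and vanish at $t=\min U$.

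As $t\to0$, the surfaces $S_t$ leave every compact set. Comparing $\wt\chi$ with a function that equals $1$ inside $\{|y|=R\}$ and $\chi$ outside $\{|y|=2R\}$, we see that $\limsup E\leq C'/R$ for all large $R$. Hence $E\to0$. The integrals $\int_{S_t}\chi^2\si=\int_{\Om_t}F$ are bounded, $2|a|\leq\chi\si$, and $\ka\to0$, $\chi\to1$ uniformly on $S_t$. Therefore
\[
\lim_{t\to0}\cM(t)=-4\lim_{t\to0}\int_{S_t}a=-4\int_\Si\Delta\chi=-2\int_\Si(j_2-j_1).
\]
The proposition now follows from (\ref{mainid}) and (\ref{JE}).
\end{proof}

\subsection{Vanishing of the mass.}
We return to the given solution, to which $U,\chi,F,K$ refer again. Call $t<0$ \emph{good} if it is a regular value of $U$ and is not one of the exceptional levels of definition \ref{config}(b). By Sard's theorem the good values form an open set of full measure.

Let $t$ be good and let $D$ be a component of $\{U<t\}$. Since $U$ is $\hg$-subharmonic and exceeds $t$ just outside $D$, the complement of $D$ has no bounded component. As $\Si\cong\RR^3$, it follows that $\partial D$ is connected. The equation $dQ=-2f\,dU$ then shows that $Q$ is a function of $U$ near $\partial D$, and hence that $f$ is constant on $\partial D$. For $x\in D$ we denote this constant by $f(x,t)$. We put $f(x,t)=0$ if $t$ is not good or if $U(x)\geq t$.

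\begin{lemma}\label{layer}
For almost every $x$, $Q(x)=2\int_{U(x)}^0f(x,t)\,dt$.
\end{lemma}

\begin{proof}
For almost every $x$ we may integrate $dQ=-2f\,dU$ along a coordinate half-line from $x$ to infinity. By the one-dimensional area formula, $Q(x)=2\int\sum\pm f\,dt$, where the sum runs over the crossings of $\{U=t\}$ and the sign is that of the derivative of $U$. For almost every $t$, the signed number of crossings of the boundary of a component $D$ is $1$ if $x\in D$, and $0$ otherwise.
\end{proof}

\begin{prop}\label{zero}
If $\ve_0$ is small enough, then $\mu=0$.
\end{prop}

\begin{proof}
Fix $t_1<0$ such that $\{U\geq t_1\}$ contains neither matter nor critical points. Choose smooth functions $j_{i,n}\geq0$, supported in a fixed compact set, with $j_{i,n}\to j_i$ in $L^4$ and $j_{2,n}>0$ on $\{U\leq t_1/2\}$. Let $u_{1,n}$ and $u_{2,n}$ tend to $1$ at infinity and solve $-\Delta u_{1,n}=j_{1,n}$ and $\Delta u_{2,n}=j_{2,n}$. Then $u_{i,n}\to u_i$ in $C^1(\Si)$, and $|y|^2|\nabla(u_{i,n}-u_i)|\to0$ uniformly in the end. Since $M>0$, for large $n$ the critical points of $U_n=\log(u_{2,n}/u_{1,n})$ lie in $\{U<t_1\}$. There $u_{2,n}$ is strictly subharmonic, so a $C^2$-small perturbation supported in this set makes $U_n$ a Morse function and the pair admissible.

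Quantities with an index $n$ refer to this pair. The functions $\ka_n$ and $\beta_n=1+\ka_nb_n/\chi_n$ are uniformly bounded, by corollary \ref{kappa} and (\ref{bchi}). Moreover $F_n\to F$ and $K_n\to K$ in $L^1$. Hence proposition \ref{mono}, (\ref{FKtrue}) and (\ref{mu}) give
\begin{equation}\label{upper}
\limsup_{n\to\infty}\int_\Si\chi^6\,(2f\ka_n-3Q\beta_n)\leq-8\pi\mu+C\eta^2\mu .
\end{equation}

We claim that the left-hand side is non-negative. Choose $\delta_n\to0$ with $\delta_n>\sup|U_n-U|$. The closure of each component of $\{U_n<t-\delta_n\}$ lies in one component of $\{U<t\}$, so $f(\cdot,t)$ is constant on it. Multiply the inequality of lemma \ref{pressure} by twice this constant, sum over the components, and integrate in $t$. By the coarea formula,
\begin{equation}\label{lower}
\int_\Si\chi_n^6\,(2f_n\ka_n-3Q_n\beta_n)\geq0,
\end{equation}
where
\[
f_n(x)=f\big(x,U_n(x)+\delta_n\big),\qquad Q_n(x)=2\int_{U_n(x)+\delta_n}^0f(x,t)\,dt .
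\]
These functions are uniformly bounded and supported in a fixed compact set, and $Q_n\to Q$ almost everywhere by lemma \ref{layer}.

For almost every $x$, either $U(x)$ is good or $\nabla U(x)=0$. In the first case $f(x,t)\to f(x)$ as $t\downarrow U(x)$, so $f_n(x)\to f(x)$. At almost every point of the second kind, $f(x)=\Delta_{\hg}U(x)=0$, and thus $Q(x)=0$. Lemma \ref{layer} and the continuity of $f(x,\cdot)$ at good values then give $f(x,\cdot)=0$, so $f_n(x)=0$. Therefore $f_n\to f$ and $Q_n\to Q$ in $L^1$, and (\ref{lower}) proves the claim.

It now follows from (\ref{upper}) that $8\pi\mu\leq C\eta^2\mu$. Since $\mu\geq0$, we conclude that $\mu=0$ when $\ve_0$ is small.
\end{proof}

\subsection{Symmetry of the original solution.}
The last step is essentially that of \cite{L80}. We include it in order to make clear that it needs no equation of state.

\medskip
\noindent\emph{Proof of theorem \ref{main} and corollary \ref{nbody}:}
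By propositions \ref{zero} and \ref{weak}, $\omega=0$, so $(\Si,\ga)$ is Euclidean space. Thus $\hg$ is conformally flat. In the rest of the proof we use the metric $\hg$, and we write $W=|\nabla U|^2$. By (\ref{hat}), the Schouten tensor is
\[
L=2\,dU\otimes dU-\tfrac12(W+Q)\,\hg,
\]
and conformal flatness gives $\nabla_kL_{ij}=\nabla_jL_{ik}$ near every good level. Taking $i,j,k$ tangential shows that $W+Q$, and hence $W$, is locally constant on such a level. Taking $i,j$ tangential and $k$ normal shows that the level is umbilic. The Codazzi and Gauss equations, together with (\ref{hat}), then show that its mean curvature and Gauss curvature are locally constant.

Let $t_*$ be the largest critical value of $U$. The levels above $t_*$ are connected, because those near infinity are. By the previous paragraph, and by continuity across the finitely many exceptional levels, on $\{U>t_*\}$ we have
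\[
\hg=dr^2+R(r)^2g_{S^2},\qquad U=U(r),\qquad U'>0,\qquad Q=Q(r),\qquad Q'=-2fU'\leq0 .
\]
Umbilicity is conformally invariant, so the good levels above $t_*$ are Euclidean spheres. Hence $\mathcal B=\{U\leq t_*\}$ is an intersection of nested closed balls, that is, a closed ball or a point.

Suppose that it is a ball. It contains a critical point with $U=t_*$. If this point is interior, $U$ is constant on $\mathcal B$ by the strong maximum principle. If it lies on $\partial\mathcal B$, then $W$, being constant on $\partial\mathcal B$, vanishes there. In both cases $\int_{\mathcal B}f=0$, so $Q=0$ on $\mathcal B$. As $Q$ is non-negative and non-increasing in $r$, it vanishes everywhere, and then so does $f$. This contradicts $M>0$.

Thus $\mathcal B$ is a point, and the rotations of $S^2$ extend to isometries of $(\Si,\hg)$ that preserve $U$. They also preserve $g$, and therefore $\varrho$ and $p$. Finally, $\{Q>0\}$ is a ball, outside of which $f=0$. \hfill$\qed$

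\section{Further remarks.}\label{further}

No property of the matter has been used other than the isotropy of its stress and the signs of $\varrho$ and $p$. Theorem \ref{main} therefore applies equally to mixtures of fluids and to collisionless matter with isotropic pressure, as long as definition \ref{config} is satisfied.

Proposition \ref{identity} and lemma \ref{pressure} are exact, and they do not require the field to be weak. Smallness was used to determine the topology of $\Si$, to construct the weight $w$ and the frame, and to absorb the Ricci term and the last term of (\ref{J}). The main obstacle to removing (\ref{small}) is that the function $P$ is sensitive to the full Ricci tensor of $\ga$, whereas the positive mass theorem uses only its trace.

\appendix

\section{Proof of proposition \ref{weak}.}

We rescale so that $\sup(\varrho+3p)=1$. Then $M\leq\sqrt{\ve_0}$. Since nothing is assumed about the geometry of $\Si$, we begin with a Sobolev-type inequality. It comes from the focusing of light rays; see \cite{BF} for the corresponding comparison geometry.

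\begin{lemma}\label{rays}
Let $q$ be a Lipschitz function tending to zero at infinity, with $V\geq\frac18$ on the support of $\nabla q$. Then, with respect to $g$,
\[
\sup|q|\leq C\big(\|\nabla q\|_{L^2}+\|\nabla q\|_{L^4}\big).
\]
\end{lemma}

\begin{proof}
Suppose first that $g$ and $V$ are smooth, and fix $x\in\Si$. The geodesics of $V^{-2}g$ issuing from $x$ are the projections of the generators of a light cone. Let $s$ be $g$-arclength along them, and let $z$ be the affine parameter, $dz=V\,ds$, with $z=0$ at $x$. Before the cut locus, write $d\mathrm{vol}_g=\ell^2\,ds\,d\Theta$, where $d\Theta$ is the solid angle at $x$.

Since $\varrho+p\geq0$, the Raychaudhuri equation shows that $\ell$ is a concave function of $z$. Thus $\ell/z$ is non-increasing, with initial value $1/V(x)$. Let $\ell_\infty$ be its limit if the geodesic minimizes forever, and let $\ell_\infty=0$ otherwise. Comparing the volume of large balls with (\ref{af}), dominated convergence gives $\int\ell_\infty^2\,d\Theta=4\pi$. Hence $d\lambda=\ell_\infty^2\,d\Theta/4\pi$ is a probability measure on rays from $x$ to infinity. Because $\ell\geq\ell_\infty z$,
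\[
\iint\zeta\,z^2\,ds\,d\lambda\leq\frac1{4\pi}\int_\Si\zeta\,d\mathrm{vol}_g\qquad\text{for every }\zeta\geq0 .
\]
Now $|q(x)|\leq\iint|\nabla q|\,ds\,d\lambda$, and $ds\leq8\,dz$ on the support of $\nabla q$. Apply H\"older's inequality with exponent $2$ where $z\geq1$ and exponent $4$ where $z\leq1$. The result follows, since $\int_1^\infty z^{-2}dz$ and $\int_0^1z^{-2/3}dz$ are finite.

In general, mollify $g$ and $V$ on a compact set. As they are $C^{1,1}$, the null energy condition then holds up to an error which has fixed compact support and tends to zero uniformly. The argument goes through with factors $1+o(1)$, and we pass to the limit.
\end{proof}

\emph{Step 1: the lapse.} In steps 1 to 3 we use the metric $\hg$, and $W=|\nabla U|^2$. Multiply Bochner's formula for $U$ by $V^2$ and integrate. By (\ref{hat}) the terms in $W^2$ cancel, and
\[
\int V^2|\nabla^2U|^2=\int V^2(f^2+3fW+2QW).
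\]
From $\int\dive(V^2W\nabla U)=0$ and $f\geq0$ we get $\int V^2W^2\leq\int V^2W|\nabla^2U|$, hence $\int V^2W^2\leq\int V^2|\nabla^2U|^2$. Since $Q\leq f$ and $V^2f\leq4\pi$, it follows that
\[
\int V^2W^2\leq C\int V^2f^2\leq CM .
\]
In terms of $g$, this implies $\int|\nabla V|_g^4\,d\mathrm{vol}_g=\int V^5W^2\leq CM$. Also
\[
\int|\nabla V|_g^2\,d\mathrm{vol}_g=\int(1-V)\Delta_gV\,d\mathrm{vol}_g\leq4\pi M .
\]
Lemma \ref{rays}, applied to $\max(V,\frac14)-1$, now gives $|U|\leq\eta$. Consequently the lemma holds for $\hg$, with no condition on the support, and (\ref{hat}) yields
\begin{equation}\label{ricsmall}
\|\Ric_{\hg}\|_{L^1}+\|\Ric_{\hg}\|_{L^2}\leq\eta .
\end{equation}

\emph{Step 2: harmonic coordinates.} Let $\Xi$ be a bounded one-form or spinor on an asymptotically flat three-manifold, with $|\nabla^*\nabla\Xi|\leq|\Ric||\Xi|$ and $\nabla\Xi=O(|y|^{-7/4})$. Put $A=\sup|\Xi|$. Integrating by parts and commuting derivatives, we find
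\begin{gather*}
\|\nabla\Xi\|_{L^4}^2\leq CA\|\nabla^2\Xi\|_{L^2},\\
\|\nabla^2\Xi\|_{L^2}^2\leq C\int|\Ric|\,\big(A^2|\Ric|+|\nabla\Xi|^2+A|\nabla^2\Xi|\big).
\end{gather*}
Together these give
\begin{equation}\label{L4}
\|\nabla\Xi\|_{L^4}^2\leq CA^2\|\Ric\|_{L^2}.
\end{equation}
Let $x^a=y^a+O(|y|^{-1/2})$, $a=1,2,3$, be $\hg$-harmonic functions, and let $A=\max_a\sup|dx^a|$. The integrated Bochner formula has no contribution from infinity, so $\|\nabla^2x^a\|_{L^2}^2\leq A^2\|\Ric_{\hg}\|_{L^1}$. By (\ref{ricsmall}), (\ref{L4}) and lemma \ref{rays},
\[
|\langle dx^a,dx^b\rangle-\delta^{ab}|\leq\eta A^2 .
\]
Hence $A\leq2$. The map $x:\Si\to\RR^3$ is a proper local diffeomorphism, and therefore a diffeomorphism. In these coordinates $|\hg-\delta|\leq\eta$, and the Christoffel symbols satisfy $\|\Gamma\|_{L^3}\leq\eta$.

\emph{Step 3: the conformal factor.} The function $\psi=1/\chi=\Psi V^{-1/2}$ satisfies $0<\psi\leq2$ and $8\,\hg^{ab}\partial_a\partial_b\psi=R_{\hg}\psi$. Integrating this equation gives $16\pi|\mu|=|\int R_{\hg}\psi|\leq\eta$. The Calder\'on-Zygmund inequality, in which the term $(\hg^{ab}-\delta^{ab})\partial_a\partial_b\psi$ can be absorbed, gives $\|\partial^2\psi\|_{L^{4/3}}+\|\partial^2\psi\|_{L^2}\leq\eta$. By Sobolev's inequalities,
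\[
\sup|\psi-1|+\|\partial\psi\|_{L^{12/5}}+\|\partial\psi\|_{L^6}\leq\eta .
\]
This completes the proof of (i), and shows that $\ga=\psi^4\hg$ is uniformly close to $\delta$. Since
\[
|\Ric_\ga|\leq C\big(|\Ric_{\hg}|+|\partial^2\psi|+|\Gamma||\partial\psi|+|\partial\psi|^2\big),
\]
we also have $\|\Ric_\ga\|_{L^{4/3}}+\|\Ric_\ga\|_{L^2}\leq\eta$.

The kernel of the Green's operator $\mathcal G=(-\Delta_\ga)^{-1}$ is at most $C/|x-x'|$ \cite{LSW}. By H\"older's inequality, $\sup\mathcal G|\Ric_\ga|\leq\eta$. The equation $w=1+2\,\mathcal G(|\Ric_\ga|\,w)$ can therefore be solved by iteration, with $1\leq w\leq2$. As $\Ric_\ga$ is H\"older continuous, $w$ is $C^2$. This proves (ii).

\emph{Step 4: the frame.} We use Witten's form of the positive mass theorem \cite{Wi,PT,Ba}. For the complete, asymptotically flat and scalar-flat metric $\ga$, it provides a harmonic spinor $\xi$, equal to a constant unit spinor plus $O(|y|^{-3/4})$ at infinity, such that
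\[
\int_\Si|\nabla\xi|^2=4\pi\mu .
\]
In particular $0\leq\mu\leq\eta$. By the Lichnerowicz formula $\nabla^*\nabla\xi=0$, so $|\xi|\leq1$, and (\ref{L4}) gives $\|\nabla\xi\|_{L^4}\leq\eta$. Lemma \ref{rays}, applied to $|\xi|-1$, then yields $|\xi|\geq\frac12$.

In dimension three, $SU(2)$ acts simply transitively on unit spinors. Hence there is a global orthonormal frame in which $\xi/|\xi|$ has constant components. Its connection form satisfies $|\omega|\leq C|\nabla(\xi/|\xi|)|\leq C|\nabla\xi|$, and it is $C^1$ because $\xi$ is $C^{2,\alpha}$. This proves (iii). \hfill$\qed$

\end{document}
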